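\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\rsw}{rsw}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ord}{ord}
\newcommand{\dlog}{d\!\log}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}

\title[Clean models on threefolds]{Clean Models for Rank One Ramification on Threefolds in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The wild ramification of a character on a smooth threefold can be made clean, in the sense of Kato, by a projective modification along the boundary. This holds over algebraically closed fields of every positive characteristic and for characters of any order.
\end{abstract}

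\maketitle

\section{Introduction}

On a curve, the wild ramification of a rank one sheaf is measured by its Swan conductors. On a smooth variety $X$ of higher dimension with a normal crossings boundary $D$, Kato attached to a character $\chi$ of $\pi_1(X\setminus D)$ a divisor $R$ and a twisted logarithmic form on its support, the refined Swan conductor \cite{Kat89, Kat94}. The ramification is called \emph{clean} if this form has no zeros. It is then governed by the generic points of $D$. Cleanness is the hypothesis in the formulas for the Euler characteristic and the characteristic class in \cite{Kat94, AS07}, and in the computation of the characteristic cycle in \cite{Yat22}.

Cleanness usually fails on a given model, and one wants to reach it by blowing up. Kato proved that this is possible on surfaces \cite[Theorem 4.1]{Kat94}. Clean models are conjectured to exist in all dimensions \cite[Conjecture 5.1.1.2]{KS08}; see also the introductions of \cite{AS11, Yat22}. The analogue for connections in characteristic zero is the theorem of Kedlaya and Mochizuki \cite{Ked11, Moc11}. To our knowledge, the conjecture has remained open beyond dimension two.

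The difficulty is that an equation for $\chi$ is only determined up to Artin--Schreier coboundaries, so the best equation must be chosen anew after each blowup. Natural invariants can go up in the process, as the residual order does in resolution of singularities \cite{Moh87, HP19}. For a function modulo $p$-th powers, a normal form was obtained by Giraud on surfaces \cite{Gir83} and by Cossart on threefolds \cite{Cos87}; see \cite{Pos24} for applications. Cossart and Piltant uniformized Artin--Schreier coverings of threefolds \cite{CP09}. These results do not give cleanness directly. Removing a term $g^p$ from an Artin--Schreier equation brings in $g$, whose pole may dominate on the new model. Moreover, for characters of order $p^s$ the refined Swan conductor need not be exact.

We settle the three-dimensional case over algebraically closed fields (Section 3 has the precise statement).

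\begin{theorem}
A rank one character on the complement of a simple normal crossings divisor in a smooth quasi-projective threefold becomes clean after a projective modification which does not change the complement.
\end{theorem}

We first make $\chi$ clean along each valuation. We then principalize ideals without destroying cleanness, and patch. Several tools come from resolution of singularities. Monomial steps along a valuation go back to Zariski and were used for foliations in \cite{CRS14}; weighted steps occur in \cite{ATW24}. Our main invariant is an analogue of the adapted order of \cite{Cos87, CP09}, and the polygons are Hironaka's \cite{Hir67, Hir84}. The derivative estimate in Lemma \ref{edge} is the one behind Moh's bound \cite{Moh87}, as worked out in \cite{HP19}. The patching follows \cite{Zar44, CP08, Pil13}.

\section{Setting}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. A \emph{pair} $(X,D)$ consists of a smooth quasi-projective threefold over $k$ and a simple normal crossings divisor, the \emph{boundary}. Let $\chi\in H^1(X\setminus D,\Q/\Z)$. Only its $p$-primary part matters, so we assume $\chi\in H^1(X\setminus D,\Z/p^s)$.

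Over a ring, such a class is represented by a Witt vector $b=(b_0,\dots,b_{s-1})$, modulo the image of $F-1$. Put
\[\omega(b)=\sum_i b_i^{p^{s-1-i}-1}\,db_i .\]
The map $\omega$ is additive and vanishes on the image of $F$. The \emph{pole order} of $b$ for a valuation $v$ is $\max_i(-p^{s-1-i}v(b_i))$. The vectors of pole order at most $N$ form a group, and their forms have logarithmic pole order at most $N$.

We recall Kato's definitions \cite{Kat89, Kat94}; see also \cite[Section 1]{Yat22}. The \emph{Swan divisor} $R=\sum R_iD_i\ge0$ records the least pole orders of representatives of $\chi$ along the components of $D$. Let $Z$ be its support. The \emph{refined Swan conductor} $\rsw\chi$ is a section of $\Omega^1_X(\log D)(R)|_Z$. Up to sign it is given, on the completion at any point, by $\omega(b)$ for any representative $b$ with poles bounded by $R$. The character is \emph{clean} at $x$ if $x\notin Z$ or if $\rsw\chi$ does not vanish at $x$. We use the following criterion. If $b$ has poles bounded by an effective divisor $R'$ and $\omega(b)$ is non-zero in the fibre of $\Omega^1_X(\log D)(R')$ at $x$, then $R=R'$ near $x$ and $\chi$ is clean at $x$. Cleanness for a larger boundary implies cleanness for $D$.

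A \emph{model} is a projective birational morphism $Y\to X$ with $Y$ integral. Its \emph{clean locus} $\Cl(Y)$ is the open set where $Y$ is smooth, the reduced preimage of $D$ has simple normal crossings, and $\chi$ is clean.

Let $\Lambda\subset\Q^r\times\Z^{3-r}$ be a lattice of rank three which projects onto $\Z^{3-r}$, and let $P=\Lambda\cap\Q^3_{\ge0}$. The first $r$ variables are the \emph{boundary variables}. Let $\mathcal A$ be obtained from $k[[P]]$ by inverting the monomials in these variables. For $\Lambda=\Z^3$ this describes a point on $r$ components of $D$.

Write $0\ne\alpha\in\Lambda$ as $p^m\alpha'$ with $\alpha'\notin p\Lambda$. For $m<s$, the vector $V^{s-1-m}[c^{1/p^m}x^{\alpha'}]$ has the form $c\,x^\alpha\dlog x^{\alpha'}$. Every element of $\mathcal A$ is congruent modulo $F-1$ to a series with exponents outside $P\cup p\Lambda$. Applying this to the successive Witt components, we represent any class over $\mathcal A$ by a sum of such vectors with $\alpha\notin P$. The form
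\[\Omega=\sum_\alpha c_\alpha\, x^\alpha\,\dlog x^{\alpha'}\]
of this representative is called a \emph{normal form}. The class of $\alpha'$ modulo $p\Lambda$ is the \emph{direction} of the term. Its component along a non-boundary variable is zero if the exponent of that variable is $0$, and non-zero if the exponent is prime to $p$. For a weight $v\in\Q_{\ge0}^3$, both $\Omega$ and the representative have pole order $\max(-v(\alpha))$. The sum of the terms attaining it is the \emph{$v$-face}.

The \emph{width} of a non-zero Laurent polynomial in $z$ is the difference of its extreme exponents. It bounds the order at $z=1$. Consider a form whose components, in a basis of logarithmic forms containing $\dlog z$, are Laurent polynomials in $z$. In its \emph{logarithmic order} at $z=1$, the order of the $\dlog z$-component is counted with $1$ added. Looking at each component gives:
\begin{itemize}
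\item[(W)] A non-zero form of width $\lambda$ has logarithmic order at most $\lambda+1$, with equality only if it is $cz^b(z-1)^\lambda\dlog z$.
\end{itemize}

\section{Results}

\begin{theorem}
Let $(X,D)$ be a pair over an algebraically closed field of characteristic $p>0$, and let $\chi\in H^1(X\setminus D,\Q/\Z)$. There is a projective birational morphism $\pi:X'\to X$ with the following properties.
\begin{enumerate}
\item $X'$ is smooth and $D'=\pi^{-1}(D)_{\rm red}$ has simple normal crossings.
\item $\pi$ is an isomorphism over $X\setminus D$.
\item $\chi$ is clean at every point of $(X',D')$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Comments.}
(a) By \cite{CP08, CP09}, a smooth quasi-projective threefold $U$ has a smooth projective compactification with simple normal crossings boundary. Hence each character of finite order on $U$ has a clean compactification $(X',D')$. If $R'$ is its Swan divisor, \cite[Section 4]{AS07} then gives, for the associated rank one sheaf $\mathcal F$,
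\[\chi_c(U,\mathcal F)=-\deg c_3\bigl(\Omega^1_{X'}(\log D')(R')\bigr).\]

(b) Cleanness is not stable under blowups with normal crossings centers. For odd $p$, the Artin--Schreier class of $(w+u^2)/t^p$ is clean along $t=0$. After blowing up $t=w=0$, it is not clean along $t=u=0$. Ordinary principalization is therefore not enough for patching.

(c) We do not claim that $\pi$ is a sequence of blowups with smooth centers. Higher rank, higher dimension and other ground fields are not treated.

\section{Auxiliary Results}

The theorem will follow from two propositions. Let $K$ be the function field of $X$.

\begin{proposition}\label{local}
Let $\nu$ be a valuation of $K/k$ with residue field $k$ and with a center on $X$. Then the center of $\nu$ on some model $Y$ lies in $\Cl(Y)$.
\end{proposition}

\begin{proposition}\label{princ}
Let $J\neq0$ be an ideal sheaf on a model $Y$. There is a model $Y'\to Y$ which is clean over $\Cl(Y)$ and on which $J$ is invertible over $\Cl(Y)$. It is obtained by successively blowing up closures of points and smooth curves which lie over $\Cl(Y)$ and at which the total transform of $J$ is not invertible.
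\end{proposition}

Three lemmas are needed. The first shows that faces of normal forms transform by substitution, the second bounds what a change of coordinates can gain, and the third describes blowups which preserve cleanness.

\begin{lemma}\label{intrinsic}
Let $v\ge0$ be a weight and $N>0$. If $\chi$ has a representative $b$ over $\mathcal A$ of pole order at most $N$, then $\Omega$ has pole order at most $N$, and $\Omega-\omega(b)$ has pole order less than $N$.
\end{lemma}

\begin{proof}
Suppose two representatives of pole order at most $M$, with $M>0$, differ by $(F-1)g$. Then $g$ has pole order at most $M/p$, and their forms differ by $\omega(g)$. If $\Omega$ had pole order $M>N$, this would show that its $v$-face is zero. Now take $M=N$.
\end{proof}

\begin{lemma}\label{edge}
Let $H=w^n+\sum_{l\ge1}h_lw^{n-l}$, where $h_l\in k[z^{\pm1}]$ has its exponents in $lI$, for a real interval $I$ of length $\lambda$. Let $\psi\in k[[z-1]]$ and $y>0$. Assume that the coefficient of $(w+\psi)^{n-l}$ in $H$ has order at least $yl$ for all $l\ge1$. Then one of the following holds.
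\begin{enumerate}
\item[(a)] $\ord(\psi-\psi_0)\ge y$ for a Laurent polynomial $\psi_0$ with exponents in $I$.
\item[(b)] $y\le\lambda+1/p$. Moreover $y\le1$ if $\lambda<1$. For $p=2$, one has $y\le3/2$ if $\lambda<3/2$, and $y<2$ if $\lambda<2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_l$ be these coefficients, and let $q$ be the largest power of $p$ dividing $n$. If $g_l\ne0$ for some $0<l<q$, take the least such $l$. Then $h_l=g_l$ by Lucas' theorem, so $y\le\lambda$ and (b) holds. Otherwise $h_q=\binom nq\psi^q+g_q$ with $\binom nq\neq0$. If $h_q$ is a $q$-th power, (a) follows.

If not, write $h_q=f^{q/Q}$, where $f$ is not a $p$-th power and $Q\ge p$. Then $f=c\psi^Q+g$ with $\ord g\ge yQ$. So $f'=g'\ne0$ has order at least $yQ-1$. If $\lambda_1\le Q\lambda$ is the width of $f'$, we get $y\le(1+\lambda_1)/Q$. This gives (b), because $\lambda_1$ is an integer, and is even for $p=2$.
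\end{proof}

Let $\chi$ be clean on a pair, and let $\Gamma$ be a point or a smooth irreducible curve having normal crossings with $D$. For $x\in\Gamma\cap Z$, let $\rho(x)\in\Omega^1(\log D)\otimes k(x)$ be the value of $\rsw\chi$, defined up to a scalar. Let $N_\Gamma(x)$ be the subspace spanned by the $df$ with $f$ in the ideal of $\Gamma$. We call $\Gamma$ \emph{admissible} if either
\begin{itemize}
\item[(A1)] $\rho(x)\notin N_\Gamma(x)$ for all $x\in\Gamma\cap Z$, or
\item[(A2)] $\Gamma\subset Z$ and $\rho(x)\in N_\Gamma(x)$ for all $x\in\Gamma$.
\end{itemize}
Points are admissible, and so are curves lying in two boundary components. Exceptional divisors are added to the boundary.

\begin{lemma}\label{adm}
Let $\pi$ be the blowup of an admissible center $\Gamma$, with exceptional divisor $E$. Then $\chi$ stays clean, with Swan divisor $\pi^*R$ in case {\rm(A1)} and $\pi^*R-E$ in case {\rm(A2)}. Let $x'$ lie over $x\in\Gamma$, and let $f$ be a coordinate at $x$ which defines $E$ at $x'$. If $\xi$ is a logarithmic vector field at $x$, then $f\xi$ is logarithmic at $x'$, and it annihilates $\rho(x')$ if $\xi$ annihilates $\rho(x)$.

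Every irreducible curve becomes admissible after finitely many blowups of its points.
\end{lemma}

\begin{proof}
Choose coordinates in which $\Gamma$ and $D$ are given by coordinate subspaces. In these coordinates one checks that $f\xi$ is logarithmic, and that the pullback of logarithmic covectors from $x$ to $x'$ has kernel $N_\Gamma(x)$. This settles (A1), where the pairing of $f\xi$ with $\pi^*(x^R\Omega)$ vanishes along $E$.

Condition (A2) says that no monomial $x^\alpha$ in $\Omega$ has the same order along $\Gamma$ as $x^{-R}$. So the poles are bounded by $\pi^*R-E\ge0$. The field $f\xi$ pairs with $f^{-1}\pi^*(x^R\Omega)$ to $\langle\xi,x^R\Omega\rangle$, which is a unit for a suitable $\xi$.

Point blowups make a curve smooth and give it normal crossings with $D$. If it is not yet admissible, then $\rho(x)\in N_\Gamma(x)$ holds at finitely many points $x$. Write $\Gamma=V(x_1,x_2)$ at such a point, blow it up, and follow $\Gamma$. If $\Gamma\not\subset Z$, then $R_3$ drops by one. If $\Gamma\subset Z$, say $R_1>0$, then $x_2$ is not a boundary variable. The minimum of $\alpha_3+R_3$ over the exponents $(-R_1,0,\alpha_3)$ of $\Omega$ is then finite and positive, and it drops by one. So the process ends.
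\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
A \emph{chart of rank $r$} is a local ring $S$ with fraction field $K$, essentially of finite type over $k$, together with a lattice $\Lambda$ as in Section 2 and a homomorphism $\Lambda\to K^*$, $\alpha\mapsto x^\alpha$, which induces $k[[P]]\cong\widehat S$. We require that $S$ dominate the local ring of the center of $\nu$ on $X$ and be dominated by $\nu$, that the preimage of $D$ lie in the boundary, and that $\nu$ be injective on boundary monomials. The chart is \emph{regular} if $\Lambda=\Z^3$, after scaling the boundary exponents. Monomials of value $0$ are scaled to have residue $1$.

Let $\alpha_0$ be an exponent of $\Omega$ of least value. By the Zariski--Perron lemma \cite[Lemma 4.2]{KK05}, $\Lambda$ has a basis consisting of elements with positive, rationally independent values and of elements $z$ of value $0$, such that finitely many prescribed elements of value $\ge0$ have non-negative coordinates along the former. We prescribe this for $P$, for the differences $\alpha-\alpha_0$, and for whichever of $\pm\alpha_0$ has value $\ge0$. Taking the $z-1$ as non-boundary variables gives a regular chart. We call this a \emph{full step}. Applied to coordinates on $X$, it produces a first chart.

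If $\Omega=0$ in some chart, a full step finishes the proof. We assume that this never happens. After a full step, the boundary exponents of $\Omega$ have a componentwise minimum $-R$. The terms attaining it form the \emph{leading form}. By Lemma \ref{intrinsic}, it is the sum of the old terms of least value, expanded in the new coordinates. We only consider charts which have a leading form.

Let $n$ be the order of the ideal of components of the leading form, divided by its boundary monomial, with respect to the logarithmic differentials of the boundary variables and the differentials of the others. Let $d$ be the least degree of its terms in the non-boundary variables. Then $d\in\{n,n+1\}$. We need a regular chart with $n=0$.

Take $r$ maximal. In any chart of rank $r$, all values of monomials then lie in the rational span of the boundary values. For $r=3$, a full step leaves a single term, and $n=0$.

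\step{Rank two.}
Take a regular chart $(t_1,t_2,u)$ with $(n,d)$ lexicographically minimal. Suppose $n\ge1$; then $d\ge2$. In the full step, $z=u^e/t^a$ with $e\ge1$. The terms of least value have $u$-exponents in $[0,d]$, and only $t^{-R}u^d$ can have exponent $d$. Some non-zero component of their sum has width at most $n/e$; if the exponent $n+1$ occurs, take the $du$-component. Hence $e=1$.

For $e=1$, the new $d$ is at most the largest $u$-exponent which occurs. So $t^{-R}u^d$ has least value, and so does another term. It follows that $a\in\N^2$ and $d\,\nu(t^a)<\nu(t^R)$. Replacing $u$ by $u-ct^a$ raises $\nu(u)$ and keeps the leading form. Iterating, we get parameters $u_m$ with increasing values $\nu(t^{a_m})$, subject to the same bound. This is impossible unless, say, $\nu(t_1)$ exceeds all multiples of $\nu(t_2)$.

Among such charts with the same $(n,d)$, take $R_1$ minimal. A full step with $t_1'=t_1/t_2^N$ lowers $R_1$ by $d$ times the first entry of $a_m$. So $a_m=(0,b_m)$ with $b_m\to\infty$, and $R_1>0$. The $u_m$ converge to a formal parameter $\hat u$. In the coordinate $u_m$, each term $t_1^{-R_1}t_2^bu_m^i$ has $b+R_2\ge(d-i)b_m$. Hence, on the divisor $t_1=0$, the $\dlog t_i$-components of $\rsw\chi$ are divisible by $\hat u^d$, and the $d\hat u$-component by $\hat u^{d-1}$. One of them is $\hat u^n$ times a unit.

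The zero locus of $\rsw\chi$ on this divisor is therefore the smooth curve $\hat u=0$. This locus is algebraic, so it is defined by an algebraic parameter $u^*$. But $\nu(u^*)$ exceeds all multiples of $\nu(t_2)$, contrary to what we have shown for every choice of $u$.

\step{Rank one: partial steps.}
Write $x^\alpha=t^au^iw^j$ and normalize $\nu(t)=1$. The symbols $t,u,w$ need not lie in $K$, but $\nu(u)$ and $\nu(w)$ are well-defined positive rationals. Complete $i,j$ to a basis $\theta,i,j$ of the dual lattice. Let $A$, $uB$, $wC$ be the corresponding components of the leading form, with the power of $t$ omitted. Then $n$ is the order of the ideal $(A,B,C)\subset k[[u,w]]$. The \emph{$\beta$-order} of a form or a series is the minimum of $i+\beta j$ over its terms. If the leading form has $\beta$-order $N$, then $A,B,C$ have $\beta$-orders at least $N$, $N-1$, $N-\beta$.

A change $w\mapsto w+\psi$ is \emph{allowed} if $\psi$ is a finite combination of non-constant monomials $t^au^i$ with $a,i\ge0$ and $(a,i,-1)\in\Lambda$. It multiplies $x^\alpha$ by $(1+\psi/w)^j$ and gives a new chart. It leaves $C$ unchanged as a function, and adds multiples of $C$ to $A$ and $B$. Changes of $u$ are treated in the same way. A linear form is allowed if it is a multiple of $u$ or of $w$, or if $(0,1,-1)\in\Lambda$.

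Let $v=(1,v_u,v_w)$ be rational, with $0\le v_u\le\nu(u)$ and $0\le v_w\le\nu(w)$. Adjoin the monomials of weight $v\ge0$, subject to $i\ge0$ if $v_u<\nu(u)$ and to $j\ge0$ if $v_w<\nu(w)$. Localizing at the center of $\nu$ gives a chart with boundary valuation $v$. This is a \emph{partial step}. By Lemma \ref{intrinsic}, the new leading form is the $v$-face, expanded at the new center. There $u=0$ if $v_u<\nu(u)$, and $u\ne0$ otherwise; likewise for $w$.

If $u\ne0$ and $w=0$, the new variables are $u'=z-1$ and $w$. Here $z$ generates the monomials with $v=j=0$, and we write $e\ge1$ for its $u$-exponent. In all cases, the new ideal is generated by the components $A,B,C$ of the face.

Suppose that some chart has $n=0$. If $d=0$, a full step finishes the proof. Otherwise, say $C(0)\ne0$. The step $(1,\nu(u),0)$ preserves this and achieves $(0,1,0)\in\Lambda$. Next take the step $(1,0,\sigma)$, with $\sigma\le\min(R,\nu(w))$ maximal such that $t^{-R}w$ lies on the face. Then $\sigma<R$, since $\Omega$ never becomes $0$, and $C$ stays a unit. Either $\sigma=\nu(w)$, or the face has a term with $j=0$, so that $(\sigma,0,-1)\in\Lambda$. In both cases the new chart is regular.

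From now on, suppose that the least order of a chart is $n\ge1$. We consider charts of order $n$ and derive a contradiction.

\step{Types of charts.}
Let $A_n,B_n,C_n$ be the parts of degree $n$. After an allowed linear change, a chart has one of five types.
\begin{itemize}
\item[$T_0$:] $d=n$, and $A_n$ is not a multiple of the $n$-th power of an allowed linear form.
\item[$T_1$:] $d=n+1$, and $B_n,C_n$ are not multiples of one such power.
\item[I:] $d=n$ and $A_n\in k^*w^n$. The \emph{apex} is the term $w^n$. Put $H=A$.
\item[II:] $d=n+1$, $B_n\in k^*w^n$ and $C_n\in kw^n$. The apex is $uw^n$. Put $H=B$.
\item[III:] $d=n+1$, $B_n=0$ and $C_n\in k^*w^n$. The apex is $w^{n+1}$. Put $H=C$.
\end{itemize}
In types I and II the apex does not contribute to $C$, so $p\mid n$. Write the apex as $u^\eps w^m$, and normalize $H$ to have the coefficient $1$ at $w^n$.

The \emph{slope} is the supremum of the $\beta\ge1$ such that, after an allowed change $w\mapsto w+\psi(u)$, the leading form has $\beta$-order $\eps+\beta m$. It lies in $\frac1{m!}\N\cup\{\infty\}$ and exceeds $1$ in types I and II. For a finite slope $\beta$, we choose $w$ realizing it. The terms with $i+\beta j=\eps+\beta m$ form the \emph{top part}. No allowed change reduces the top part to the apex.

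A chart of type I is \emph{small} if $\beta<2$, or if $\beta=2$ and the top part contributes to $B$ or $C$. A chart of type II is \emph{small} if $\beta<3/2$, or if $\beta=3/2$ and a term of the top part other than the apex contributes to $B$. A chart of type III is \emph{sharp} if $\beta=2$ and, for a suitable $w$, the top part consists of the apex and of a term $u^2w^n$ which contributes to $B$ but not to $C$. We rank the charts by
\[T_0\ <\ \text{small I}\ <\ T_1\ <\ \text{small II}\ <\ \text{other I and II}\ <\ \text{III}.\]
Small charts of one type are ranked by $\beta$. The other charts of types I and II are ranked by $\beta+\eps$, with type I first in a tie. Charts of type III are ranked by $\beta$, with sharp ones first. There is no infinite descending chain, so it suffices to pass from any chart to a lower one.

Call a chart \emph{mixed} if $A_n,B_n,C_n$ are not multiples of the $n$-th power of one allowed linear form. A mixed chart has type $T_0$ or $T_1$, or is small of type I. Indeed, in type I it has a term $u^iw^{n+1-i}$ with $i\ge2$ which contributes to $B$ or $C$. Then $\beta\le i/(i-1)\le2$, and for $\beta=2$ this term lies in the top part.

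\step{The move.}
Let $\beta$ be the slope. For $T_0$ and $T_1$, put $\beta=1$ and let the top part consist of the terms of degree $d$. For infinite slope, let $\beta$ be a large integer and choose $w$ accordingly. Let $N$ be the $\beta$-order of the leading form. Take $\sigma$ maximal such that $\sigma\le\nu(u)$, $\beta\sigma\le\nu(w)$, $\sigma N\le R$, and the top part lies on the face of $v=(1,\sigma,\beta\sigma)$. Then $\sigma>0$, and $\sigma N<R$ since $\Omega$ never becomes $0$. The other terms of the face have $i+\beta j<N$.

The allowed changes among
\[u\mapsto u+ct^\sigma,\qquad w\mapsto w+\sum_{i<\beta}c_it^{(\beta-i)\sigma}u^i\]
preserve $v$ and the leading form. If they can increase $\sigma$, we perform them and start again. This stops, since non-trivial changes exist only for $\sigma$ in a discrete set, and $\sigma<R/N$. We then use these changes, and $w\mapsto w+cu^\beta$ if it is allowed, to achieve first $\nu(u)>\sigma$ and then $\nu(w)>\beta\sigma$, whenever possible. Finally we take the partial step $v$. There are three cases for the new center.
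\begin{itemize}
\item[(0)] $u=w=0$. No allowed change $w\mapsto w+\sum_{0<i<\beta}c_iu^i$ turns the face into the top part, since otherwise $\sigma$ could be increased.
\item[(1)] $u\neq0$ and $w=0$. Then $e\ge2$. For infinite slope, this case is excluded by taking $\beta$ so large that $R/N<\nu(u)$.
\item[(2)] $w\ne0$.
\end{itemize}
From now on, $A,B,C,H$ refer to the face. By the minimality of $n$, they have order at least $n$ at the new center.

\step{Case (2).}
Let $G$ be a component which contains $w^n$ and whose terms satisfy $i+\beta j\le\beta n$. We claim that its order is less than $n$. Applied to $H$, this excludes case (2) for types I--III.

Consider the lattice of pairs $(i,j)$ belonging to monomials of weight $0$. Suppose $u=0$. The lattice does not contain $(0,1)$, since otherwise $\nu(w)$ could be raised. So $G(0,w)$ has width at most $n/2$.

Suppose $u\neq0$. Take a basis $(e,0)$, $(-i_0,e')$ with $0\le i_0<e$ and $e'\ge1$, and let $z,z_2$ be the corresponding monomials. If $e'\ge2$, then setting $z=1$ in $G/w^n$ gives a non-zero Laurent polynomial of width at most $n/2$. If $e'=1$, then $i_0>\beta$, since otherwise $\nu(w)$ could be raised. A term $u^iw^{n-l}$ with $l\ge1$ then has the $z$-exponent $(i-li_0)/e\in(-l,0)$. Setting $z_2=1$ gives a non-zero Laurent polynomial of width less than $n$. This proves the claim.

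\step{Types $T_0$ and $T_1$.}
In case (0), the face has a term of degree less than $d$. For $T_0$ this lowers the order. For $T_1$ it gives a mixed chart with $d=n$, which is lower.

In the other cases we may assume that $u\ne0$ and $e\ge2$, interchanging $u$ and $w$ if necessary. Let $G\ne0$ be a component of degree at most $n$, and let $j$ be its degree in $w$. If $j<n$, its order is at most $j+(n-j)/2<n$. So $j=n$, and $w=0$ at the center by the claim. The coefficient of $w^{n-l}$ has order at least $l$ and width at most $l/2$. Hence $G\in kw^n$. This contradicts the definition of $T_0$, for $G=A$, and of $T_1$, for $G=B,C$.

\medskip
For types I--III, the new ideal contains $H$, which has order $n$ and contains $w^n$. So a new chart which is not mixed has the linear form $w+cu$, with $u'$ in place of $u$ in case (1). Its slope $y$ is then computed with a parameter $\tilde w=w+\psi$. If it is infinite, the estimates below apply to every finite $y$. For types I and II, the component $C$ has degree at most $n-2$ in $w$, so the new chart does not have type III. If in addition $C=0$, then $A$ and $B$ are polynomials in $w^p$ and do not depend on the choice of $\tilde w$.

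\step{Case (0).}
If the type is unchanged, then $y<\beta$. Otherwise the truncation of $\psi$ to degrees less than $\beta$ would turn the face into the top part. Type I leads to $T_0$ or to type I. From type III, every other type is lower, and so is a mixed chart from type II. It remains to treat the passage from type II to type I. For infinite slope there is nothing to prove. Otherwise we show that $y\le\beta+1$, and that the new chart is small if the old one is.

Suppose $C\ne0$. Its leading coefficient in $w$ comes from terms with $j=n-l$, where $l\ge1$. It is independent of $\tilde w$, has degree at most $1+\beta l$, and has order at least $yl$. So $y\le\beta+1$. If $\beta\le3/2$, then $yl\le\lfloor1+3l/2\rfloor\le2l$. So $y\le2$, and for $y=2$ the new top part contributes to $C$.

Suppose $C=0$. Let $a_0+a_1u$ be the coefficient of $w^n$ in $A$, so that $a_0\ne0$. Put $G=A-(a_0+a_1u)B$.

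If $G=0$, then $B$ has $y$-order at least $yn$. For $y>\beta$, truncating $\psi$ would give $B=(w+\psi_1)^n$ with $\deg\psi_1\le\beta$. The old top part would then reduce to the apex. So $y\le\beta$.

If $G\ne0$, its leading coefficient belongs to $w^{n-l}$ for some $l\ge2$. It has degree at most $1+\beta l$ and order at least $yl-1$. So $y\le\beta+1$. If $\beta<3/2$, its order is at most $2l-1$. Hence $y\le2$, and for $y=2$ the new top part contributes to $B$.

Finally, let the old chart be small with $\beta=3/2$. Then $B$ is not of the form $(w+\psi_1)^n$ with $\deg\psi_1\le1$. So the coefficient in $B$ of some $\tilde w^{n-l}$, with $l\ge2$, has order at most $3l/2$. Thus $yl-1\le3l/2$. Again $y\le2$, and for $y=2$ the new top part contributes to $B$.

\step{Case (1) for small charts.}
The terms with $j=m-l$ have $0\le i\le\eps+\beta l$, so they have width at most $(\eps+\beta l)/e$. In types I and II, their contributions to $A$ and $B$ must have order at least $l$, and their contribution to $C$ order at least $l+1$. Only exponents $i\ge1$ contribute to $B$.

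For a small chart of type I, this forces $B=C=0$, and also $A=w^n$ if $\beta<2$. For a small chart of type II, it forces $B=w^n$ and $C=0$. Hence $\beta<3/2$, and every term other than the apex has $l\ge2$. Such terms have width less than $l$, so they vanish. Both conclusions contradict the definitions.

\step{Case (1) for the other charts of types I and II.}
We may assume that the new chart is not mixed. Let $u'^{\eps'}\tilde w^n$ be its apex and $A',B',C$ its components. Their $y$-orders are at least $\eps'+yn$, $\eps'+yn-1$ and $\eps'+yn-y$.

(i) If $C\ne0$, its leading coefficient in $w$ gives $\eps'+yl\le(\eps+\beta l)/2$ for some $l\ge1$.

(ii) Suppose that $C=0$ and that the directions of the terms are not all proportional. Let $G\ne0$ be the linear combination of $A$ and $uB$ which annihilates the direction of the apex. Its degree in $w$ is $n-l$ with $l\ge2$. It is a combination of $A'$ and $B'$. If $\eps'=1$, it is a multiple of $A'$, because $A'$ then has no term $w^n$. Its leading coefficient gives $yl+2\eps'-1\le(\eps+\beta l)/2$.

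(iii) Otherwise the face is $H$ times a single term, and $H$ has $y$-order at least $yn$. The coefficient of $w^{n-l}$ in $H$ has $u$-exponents in $[0,\beta l]$. If no non-zero $\psi$ is allowed, then $y\le\lambda:=\beta/e$ directly. Otherwise, dividing $w$ by a monomial puts us in the situation of Lemma \ref{edge}. In its case (a), $\psi_0$ is an allowed change of degree at most $\beta$, and we may replace $\psi$ by it. As the top part does not reduce to the apex, a lower coefficient survives, and $y\le\lambda$. So the bounds of Lemma \ref{edge}(b) hold in all cases.

If $\eps=1$, these inequalities give $y\le\beta/2+3/4$ for $\eps'=0$, and $y\le(\beta+1)/2$ for $\eps'=1$. The new chart is lower.

If $\eps=0$, then $\beta\ge2$. For $\eps'=0$ we get $y\le(\beta+1)/2<\beta$. For $\eps'=1$, cases (i) and (ii) give $y+1<\beta/2+1\le\beta$.

This leaves (iii) with $\eps=0$ and $\eps'=1$. The common direction is then that of $z$, and it has no $u$-component. So $p\mid e$, and $1<y\le(\beta+1)/p$. Hence $y+1<\beta$, unless $p=2$ and $\beta\le3$. For $\beta=3$, Lemma \ref{edge} gives $y<2$, which suffices. For $\beta<3$, it gives $y\le3/2$. All terms contribute to $B'$, so the new chart is small.

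\step{Case (1) for type III.}
We may assume that the new chart has type III. If $\beta<2$, comparing orders with widths gives $C=w^n$. Then $A'$ and $B'$ have order greater than $n$, and the same comparison reduces the face to the apex. This is impossible.

Let $\beta\ge2$, and apply Lemma \ref{edge} to $C$ as in (iii). Its case (b) gives $y<\beta$. Otherwise we may assume $\psi=0$, after an allowed change of degree at most $\beta$. The face has terms with $j=m-l$ for some $l\ge1$, and (W) gives $yl\le\beta l/2+1$.

So $y<\beta$, unless $y=\beta=e=2$ and the face consists of the apex and of $cw^nz^b(z-1)\dlog z$, up to a monomial. In this situation, the term with $i=0$ has no $u$-component. So $\dlog z$ has none, and neither has the term with $i=2$. The condition that the top part of $C$ be $w^n$ determines $w$ up to higher terms. Hence the old chart is not sharp. The new chart is sharp, and therefore lower.
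\end{proof}

\begin{proof}[Proof of Proposition \ref{princ}]
We work over $\Cl(Y)$, write $D$ for the current boundary, and remove the divisorial part of $J$. Let $\mu$ be the maximal order of $J$, and let $\Sigma$ be the locus of order $\mu$ of its successive weak transforms. By Lemma \ref{adm} and induction on $\mu$, it suffices to make $\Sigma$ empty by admissible blowups with centers in $\Sigma$. We use the following theorem \cite[Proposition 4.4]{CP08}, \cite{Cut09}.
\begin{itemize}
\item[(O)] Let an ideal on a smooth quasi-projective threefold have maximal order $\mu$ and vanish in codimension at least two. Then finitely many blowups of points and smooth curves, lying in the loci of order $\mu$ of the successive weak transforms, make the order less than $\mu$ everywhere.
\end{itemize}

Call a vector field $\xi$ \emph{transversal} at $x\in\Sigma$ if some initial form of degree $\mu$ of $J$ does not vanish on $\xi(x)$. Under a blowup with center in $\Sigma$, a point $x'$ over $x$ lies in $\Sigma$ only if these forms are invariant under translation along the normal line $x'$. In the notation of Lemma \ref{adm}, the field $f\xi$ is then transversal at $x'$.

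\step{Step 1: the old boundary.}
Treat the initial boundary components $D_0$ in turn. Make each curve of $\Sigma\cap D_0$ which lies in no other component admissible, and blow it up. Afterwards all curves of $\Sigma\cap D_0$ lie in two components, and this persists. So (O) for the ideal $J+\mathcal O(-\mu D_0)$ uses only admissible centers, and separates $\Sigma$ from $D_0$.

By induction along the blowups, each point of $\Sigma$ has a transversal field tangent to the exceptional components. At the end of this step, it thus has a transversal logarithmic field. This also persists.

It follows that a smooth curve $\Gamma\subset\Sigma\cap D$ has normal crossings with $D$. Locally it is $V(t,w)$, where $t$ is a boundary variable and $w$ is not. The transversal logarithmic fields at its points are those which do not annihilate $dw$.

Let $\Sigma^\sharp$ be the set of $x\in\Sigma\cap Z$ at which no transversal logarithmic field annihilates $\rho(x)$. It is closed. By Lemma \ref{adm}, the new $\Sigma^\sharp$ maps into the old one under admissible blowups. The curve $\Gamma$ satisfies (A1) if it misses $\Sigma^\sharp$, and (A2) if it lies in $\Sigma^\sharp$.

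\step{Step 2: the case $\Sigma^\sharp=\emptyset$.}
Make the curves of $\Sigma$ which do not lie in $D$ admissible, and blow them up. All later curves of $\Sigma$ lie in $D$. So (O) uses only admissible centers, and we are done.

\step{Step 3: removal of $\Sigma^\sharp$.}
By point blowups, make the curves of $\Sigma^\sharp$ smooth. Later blowups create only smooth curves in $\Sigma^\sharp$: lines in exceptional planes, and at most one section over a blown-up curve. Now blow up curves of $\Sigma^\sharp$ as long as there are any, then blow up all its points, and repeat. Each run of curve blowups is finite, because the Swan conductor of the component containing the curve drops by one.

Suppose that the process is infinite. Then there is an infinite chain of points in the successive sets $\Sigma^\sharp$. Each lies on one boundary component (\emph{free}) or on two (\emph{satellite}). Call it \emph{isolated} if it is blown up as a point. The chain is not eventually free, since the conductor would drop at every step.

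Restrict the initial forms of $J$ to the intersection of the boundary components through a point of the chain. They become multiples of the $\mu$-th power of one linear form. This is clear at a satellite point. If it failed at a free point, the next point would be free with the same property, and so on. Hence there are formal coordinates $u_1,u_2,w$ such that the boundary is $u_1=0$ or $u_1u_2=0$, some element of $J$ contains $w^\mu$, and $\rho\in k\,dw$. The term $u^{-R}w$ occurs in $\Omega$, and $u^{-R}$ does not.

Let $\Delta$ be the convex hull of the quadrants with the following corners:
\begin{itemize}
\item $(a,i)/(\mu-j)$, for the monomials $u_1^au_2^iw^j$ with $j<\mu$ in elements of $J$;
\item $(a,i)+R$, for the exponents $(a,i,0)$ of $\Omega$;
\item $R=(R_1,R_2)$ itself.
\end{itemize}
A vertex $v\in\N^2$ is \emph{solvable} if a change $w\mapsto w+cu^v$ removes it. By Lemma \ref{intrinsic}, such a change does not enlarge $\Delta$ and does not affect the other vertices. Removing solvable vertices in order of increasing degree, we reach in the limit \emph{prepared} coordinates, in which there are none. Let $(\gamma,\beta)$ be the leftmost vertex. Prepared coordinates have the following properties.
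\begin{itemize}
\item[(P1)] $a+i\ge1$ on $\Delta$. At a free point, $(0,1)\notin\Delta$.
\item[(P2)] $\Sigma^\sharp$ has a curve through the point inside $u_1=0$ if and only if $\gamma\ge1$. This curve is $V(u_1,w)$.
\item[(P3)] Suppose this curve is blown up, or the point is blown up and the next point has $u_2/u_1=0$. Then the next point has $w/u_1=0$. The coordinates stay prepared, and $\Delta$ is transformed by $(a,i)\mapsto(a-1,i)$, respectively $(a,i)\mapsto(a+i-1,i)$.
\end{itemize}
Indeed, the inequality in (P1) holds in any coordinates, and at a free point $(0,1)$ would be a solvable vertex. If $\gamma\ge1$, the formal curve $V(u_1,w)$ satisfies the equations of $\Sigma^\sharp$. Conversely, a curve $V(u_1,w+\psi(u_2))$ in $\Sigma^\sharp$ gives $\gamma\ge1$ for the parameter $w+\psi$. If $\psi\neq0$, it makes $(0,\ord\psi)$ a solvable vertex. In (P3), a non-zero value of $w/u_1$ would make $(1,0)$ solvable, by (P1) at the next point. The rest follows from Lemma \ref{adm}, since monomial substitutions preserve normal forms up to terms without poles. The same statements hold with $u_1$ and $u_2$ interchanged, (P2) only at satellite points.

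The chain is not eventually satellite. Otherwise all steps would be as in (P3), and $\gamma<1$ at the isolated points. The $u_2$-chart of a point blowup replaces $\beta$ by $\gamma+\beta-1<\beta$, and no other step raises $\beta\in\frac1{\mu!}\N$. So eventually only $u_1$-charts occur. The lowest vertex has height less than $1$, and its abscissa then decreases indefinitely. This is absurd.

We now follow $\beta$ along the isolated free points. There $\beta>0$, by (P1) and (P2). If the next point is free, a change $u_2\mapsto u_2+cu_1$ and a new preparation put us in the situation of (P3), without affecting the leftmost vertex. So $\beta$ does not increase.

Otherwise, finitely many steps of type (P3) lead to a satellite point whose blowup has a free successor. There $z=cu_2/u_1$ equals $1$. Let $a+i=\delta$ be the lowest face of the polygon at this satellite point, and let $\lambda$ be its height. It comes from a face of the polygon at the free point, parallel to a primitive vector $(-e_2,e)$ with $e\ge2$. So $\lambda\le\beta/e$.

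The face gives polynomials in $z$ and $w/u_1^\delta$ coming from $J$, one of them monic as in Lemma \ref{edge}, and it gives a face of $\Omega$. In prepared coordinates at the new point, let $y$ be the least height of the polygon at abscissa $\delta-1$. The bounds below show that $y$ is finite, so it is the new value of $\beta$.

If $\delta\notin\Z$, only $J$ contributes, and preparation does not affect this abscissa. So $y\le\lambda<\beta$.

If $\delta\in\Z$, then $\delta-1$ curve blowups move the vertex to $(0,y)$, and (P1) gives $y>1$. In particular $R$ is not on the face. Preparation adds a series $\psi(z)$ to $w/u_1^\delta$, and we apply Lemma \ref{edge}. In its case (b), we get $\lambda\ge1$ and $y\le\lambda+1/2<\beta$. In its case (a), replace $\psi$ by $\psi_0$. Some term on the face survives, since the vertices are not solvable. If it comes from $J$, then $y\le\lambda$. If it comes from $\Omega$, then $y\le\lfloor\lambda\rfloor+1$ by (W). Again $\lambda\ge1$, so $y\le\beta$.

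Equality requires that $\beta=e=2$, that $J$ contribute nothing after the change $\psi_0$, and that the contribution of $\Omega$ be $cz^b(z-1)\dlog z$, up to a monomial. At the old free point, the lower of these two terms has $u_2$-exponent $0$, hence no $u_2$-component. So the term at the leftmost vertex has none either. At the new point, the term at the leftmost vertex does have a $u_2$-component. Both statements refer to the choice of $w$ for which $J$ does not contribute to this vertex, and the second one persists along free steps which keep $\beta$.

So equality cannot occur twice in succession. Since there are infinitely many passages through satellite points, $\beta$ decreases indefinitely. This contradiction completes the proof.
\end{proof}

\section{Proof of the Theorem}

With Proposition \ref{princ} at hand, two models can be glued.

\begin{lemma}\label{patch}
Let $Y_2\to Y_1$ be a morphism of models, and put $U_1=\Cl(Y_1)$. Let $G\subset U_1$ be a finite union of curves which are closed in $Y_1$. Let $\Phi$ be the union of the other curves of $U_1$ over whose generic points $Y_2\to Y_1$ is not an isomorphism. Then there is a model $Y\to Y_1$ which is an isomorphism over $U_1\setminus\Phi$, such that every valuation with center in $\Cl(Y_1)$ or in $\Cl(Y_2)$ has its center in $\Cl(Y)$.
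\end{lemma}

\begin{proof}
Write $Y_2$ as the blowup of an ideal. On $U_1$, remove its divisorial part and keep only the primary components belonging to the curves of $\Phi$. Apply Proposition \ref{princ} to an extension of this ideal to $Y_1$. The resulting model $Y_1'$ is clean over $U_1$ and isomorphic to $Y_1$ over $U_1\setminus\Phi$. It dominates $Y_2$ over the generic points of $\Phi$.

Write $Y_1'$ as the blowup of an ideal $J_1$. Apply Proposition \ref{princ} to $J_1\mathcal O_{Y_2}$, and then blow up $J_1$. We obtain a model $Y_2'\to Y_1'$ which is clean over $\Cl(Y_2)$.

Localize at the generic point of a curve of $U_1$ not contained in $G$. There $Y_1'$ is regular of dimension two and dominates $Y_2$. Each center used for $Y_2'$ which survives the localization is a regular closed point at which $J_1$ is not invertible. By the factorization theorem for regular surfaces \cite[Theorem 4.1]{Lip69}, $Y_1'$ also dominates the blowup of this point. Hence $Y_2'=Y_1'$ after localization.

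It follows that $Y_2'\to Y_1'$ is an isomorphism over $U_1\setminus G'$, where $G'$ is the union of $G$ and a finite subset of $U_1$. The set $G'$ is closed in $Y_1$. Write $Y_2'$ as the blowup of an ideal on $Y_1'$, and replace this ideal by its divisorial part over $U_1$. This changes it only over $G'$. The blowup $Y$ of the new ideal equals $Y_1'$ over $U_1$, and equals $Y_2'$ over $Y_1\setminus G'$.
\end{proof}

\begin{proof}[Proof of the theorem]
Every valuation of $K/k$ with a center on $X$ specializes to one with residue field $k$. By Proposition \ref{local}, the clean loci of the models therefore give an open covering of the Zariski--Riemann space over $X$. This space is quasi-compact, so finitely many models suffice. Given two of them, Proposition \ref{princ} lets us assume that one dominates the other, without losing any valuation from its clean locus. Lemma \ref{patch}, with $G=\emptyset$, then replaces the two by one. By induction we obtain a model $Y$ with $\Cl(Y)=Y$.

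It remains to achieve (2). Consider the finitely many curves of $X\setminus D$ over which $Y\to X$ is not an isomorphism. Blow up points over $D$ until their closures are smooth and meet the boundary transversally, at points on only one component. At such a point, let the curve be $u=w=0$ and the boundary $t=0$. After $N$ further point blowups along the curve, an exponent $(a,i,j)$ of $\Omega$ becomes $(a+N(i+j),i,j)$. For large $N$, only terms with $i=j=0$ still have a pole, so $\chi$ is clean there. We obtain a smooth model $X_1$, isomorphic to $X$ over $X\setminus D$, such that the union $G$ of these closures lies in $\Cl(X_1)$.

By Proposition \ref{princ}, there is an everywhere clean model $Y_2$ which dominates $X_1$ and agrees with $Y$ over $X\setminus D$. Apply Lemma \ref{patch} to $Y_2\to X_1$ and $G$. The set $\Phi$ lies over $D$, and $X\setminus D\subset\Cl(X_1)$. The resulting model $X'$ is therefore isomorphic to $X$ over $X\setminus D$, and $\Cl(X')=X'$. This proves (1), (2) and (3).
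\end{proof}

\begin{thebibliography}{ATW24}

\bibitem[AS07]{AS07} A.~Abbes and T.~Saito, \emph{The characteristic class and ramification of an $\ell$-adic \'etale sheaf}, Invent. Math. \textbf{168} (2007), 567--612.

\bibitem[AS11]{AS11} A.~Abbes and T.~Saito, \emph{Ramification and cleanliness}, Tohoku Math. J. \textbf{63} (2011), 775--853.

\bibitem[ATW24]{ATW24} D.~Abramovich, M.~Temkin and J.~W{\l}odarczyk, \emph{Functorial embedded resolution via weighted blowings up}, Algebra Number Theory \textbf{18} (2024), 1557--1587.

\bibitem[Cos87]{Cos87} V.~Cossart, \emph{Forme normale d'une fonction sur un $k$-sch\'ema de dimension 3 et de caract\'eristique positive}, G\'eom\'etrie alg\'ebrique et applications I (La R\'abida, 1984), Hermann, Paris, 1987, 1--21.

\bibitem[CP08]{CP08} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of threefolds in positive characteristic I}, J. Algebra \textbf{320} (2008), 1051--1082.

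\bibitem[CP09]{CP09} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of threefolds in positive characteristic II}, J. Algebra \textbf{321} (2009), 1836--1976.

\bibitem[CRS14]{CRS14} F.~Cano, C.~Roche and M.~Spivakovsky, \emph{Reduction of singularities of three-dimensional line foliations}, RACSAM \textbf{108} (2014), 221--258.

\bibitem[Cut09]{Cut09} S.~D. Cutkosky, \emph{Resolution of singularities for 3-folds in positive characteristic}, Amer. J. Math. \textbf{131} (2009), 59--127.

\bibitem[Gir83]{Gir83} J.~Giraud, \emph{Forme normale d'une fonction sur une surface de caract\'eristique positive}, Bull. Soc. Math. France \textbf{111} (1983), 109--124.

\bibitem[Hir67]{Hir67} H.~Hironaka, \emph{Characteristic polyhedra of singularities}, J. Math. Kyoto Univ. \textbf{7} (1967), 251--293.

\bibitem[Hir84]{Hir84} H.~Hironaka, \emph{Desingularization of excellent surfaces}, in: Resolution of surface singularities, Lecture Notes in Math. 1101, Springer, 1984.

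\bibitem[HP19]{HP19} H.~Hauser and S.~Perlega, \emph{Characterizing the increase of the residual order under blowup in positive characteristic}, Publ. Res. Inst. Math. Sci. \textbf{55} (2019); arXiv:1906.09593.

\bibitem[Kat89]{Kat89} K.~Kato, \emph{Swan conductors for characters of degree one in the imperfect residue field case}, Contemp. Math. \textbf{83} (1989), 101--131.

\bibitem[Kat94]{Kat94} K.~Kato, \emph{Class field theory, $\mathcal D$-modules, and ramification on higher dimensional schemes I}, Amer. J. Math. \textbf{116} (1994), 757--784.

\bibitem[Ked11]{Ked11} K.~S. Kedlaya, \emph{Good formal structures for flat meromorphic connections II: excellent schemes}, J. Amer. Math. Soc. \textbf{24} (2011), 183--229.

\bibitem[KK05]{KK05} H.~Knaf and F.-V. Kuhlmann, \emph{Abhyankar places admit local uniformization in any characteristic}, Ann. Sci. \'Ecole Norm. Sup. \textbf{38} (2005), 833--846.

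\bibitem[KS08]{KS08} K.~Kato and T.~Saito, \emph{Ramification theory for varieties over a perfect field}, Ann. of Math. \textbf{168} (2008), 33--96.

\bibitem[Lip69]{Lip69} J.~Lipman, \emph{Rational singularities, with applications to algebraic surfaces and unique factorization}, Publ. Math. IH\'ES \textbf{36} (1969), 195--279.

\bibitem[Moc11]{Moc11} T.~Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque \textbf{340} (2011).

\bibitem[Moh87]{Moh87} T.~T. Moh, \emph{On a stability theorem for local uniformization in characteristic $p$}, Publ. Res. Inst. Math. Sci. \textbf{23} (1987), 965--973.

\bibitem[Pil13]{Pil13} O.~Piltant, \emph{An axiomatic version of Zariski's patching theorem}, RACSAM \textbf{107} (2013), 91--121.

\bibitem[Pos24]{Pos24} Q.~Posva, \emph{Resolution of $1$-foliations singularities on surfaces and threefolds}, arXiv:2405.05735.

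\bibitem[Yat22]{Yat22} Y.~Yatagawa, \emph{Singular support and characteristic cycle of a rank one sheaf in codimension two}, arXiv:2206.02989.

\bibitem[Zar44]{Zar44} O.~Zariski, \emph{Reduction of the singularities of algebraic three dimensional varieties}, Ann. of Math. \textbf{45} (1944), 472--542.

\end{thebibliography}

\end{document}
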